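\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{coralph}[mainthm]{Corollary}
\theoremstyle{remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\fq}{\mathfrak q}

\begin{document}
\title[Holomorphic Anosov diffeomorphisms on tori]{Holomorphic Anosov diffeomorphisms on tori: a homogenization viewpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every topological conjugacy between a holomorphic diffeomorphism and a hyperbolic toral automorphism is biholomorphic for a translation-invariant complex structure on the torus. This proves Ghys' conjecture on holomorphic Anosov diffeomorphisms for tori and their finite quotients in all dimensions, and answers a question of Zhang. For a general ergodic affine automorphism of $\Gamma\backslash G$, we replace the bi-Lipschitz hypothesis in Zhang's rigidity theorem by $W^{1,1}$ regularity of the inverse conjugacy.

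The main step is to show that the complex structure of an unstable leaf becomes linear at large scales. This determines the derivative at periodic points, and a count of Ruelle resonances then shows that the conjugacy is holomorphic.
\end{abstract}
\maketitle

\section{Introduction}
Real tori of dimension at least six carry complex structures that are not those of complex tori (see \cite{cop}). Xu--Zhang \cite{xz} showed that such a structure can be invariant under a partially hyperbolic automorphism. The corresponding problem for Anosov maps is raised in \cite{z1,z2}.

\begin{problem}\label{prob}
Let $X$ be a compact complex manifold homeomorphic to a torus. If $X$ admits a holomorphic Anosov diffeomorphism, must it be a complex torus?
\end{problem}

This is the toral case of a conjecture of Ghys \cite{ghys}, according to which every holomorphic Anosov diffeomorphism is an affine map of a complex infra-nilmanifold. Ghys proved the conjecture for surfaces. Cantat \cite{can} proved it for projective manifolds when $E^s$ and $E^u$ are holomorphic or one of them has complex dimension one. Zhang \cite{z2} recently settled the codimension-one case without projectivity, and solved Problem~\ref{prob} when $E^s$ and $E^u$ are holomorphic.

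By Franks \cite{fra} and Manning \cite{man}, the diffeomorphism in Problem~\ref{prob} is topologically conjugate to a linear one. Zhang \cite[Theorem~A]{z1} showed that a \emph{bi-Lipschitz} conjugacy between a holomorphic diffeomorphism and an ergodic affine automorphism is smooth. The Franks--Manning conjugacy, however, is a priori only H\"older. In this paper we remove the regularity assumption for hyperbolic toral automorphisms.

\subsection{Unstable leaves at large scales}
The conjugacy identifies each unstable leaf with a Euclidean space, on which the complex structure is quasi-periodic but may be very irregular. Instead of differentiating the conjugacy, we look at the leaf from far away.

Let $u$ be the complex dimension of the leaf. A holomorphic $u$-form $\alpha$ is closed, and its squared $L^2$ norm is a constant multiple of $\int\alpha\wedge\bar\alpha$. By the div-curl lemma of Murat and Tartar \cite{mur,tar}, this integral survives weak limits. We use this fact first to construct an invariant holomorphic volume form on the leaves, and then to show that rescaled holomorphic functions converge to solutions of constant-coefficient Cauchy--Riemann equations. It follows that $f$ has the same periodic eigenvalues as its linear model.

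For smooth maps, equality of periodic data does not make the conjugacy smooth \cite{lla}. For holomorphic maps it does, because it leaves too few Ruelle resonances on $(0,1)$-forms.

Several of the techniques are borrowed. The iteration in Section~\ref{sec:linear} follows the compactness method of Avellaneda--Lin \cite{al}, and scales are selected by Gram determinants as in Colding--Minicozzi \cite{cm} and Kleiner \cite{kle}. For homogenization of complex structures in dimension one see \cite{arst}, and for the relation between resonances and cohomology see \cite{gal}.

\subsection{Main results}
\begin{mainthm}\label{thmA}
Let $f$ be a holomorphic diffeomorphism of a compact complex manifold $X$ of dimension $n$, and let $A$ be a hyperbolic affine automorphism of $\TT^{2n}$. Suppose that $h\colon X\to\TT^{2n}$ is a homeomorphism with
\[h\circ f=A\circ h.\]
Then there is a translation-invariant complex structure $J$ on $\TT^{2n}$ for which $h$ is biholomorphic. In particular, $h$ is $C^\infty$ and $A$ is $J$-holomorphic.
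\end{mainthm}

We do not assume that $f$ is Anosov or that $X$ is K\"ahler. In the full setting of \cite[Theorem~A]{z1}, one weak derivative of $h^{-1}$ is enough.

\begin{mainthm}\label{thmB}
Let $\Gamma$ be a cocompact lattice in a simply connected real Lie group $G$, and let $A$ be an affine automorphism of $\Gamma\backslash G$, ergodic for the Haar measure. Let $f$ be a holomorphic diffeomorphism of a compact complex manifold $(X,J_X)$, and let $h\colon X\to\Gamma\backslash G$ be a homeomorphism with $h\circ f=A\circ h$. Suppose that $h^{-1}$ is of class $W^{1,1}$.
\begin{itemize}
\item The map $h$ is a $C^\infty$ diffeomorphism, and $h_*J_X$ lies in a finite-dimensional space of tensors that depends only on $A$.
\item If $A$ is weakly mixing, then $h_*J_X$ is left-invariant.
\end{itemize}
\end{mainthm}

\subsection{Applications to Anosov diffeomorphisms}
Theorem~\ref{thmA} gives a positive answer to Problem~\ref{prob}.

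\begin{coralph}\label{corC}
Let $X$ be a compact complex manifold with a finite cover homeomorphic to a torus. If $X$ admits a holomorphic Anosov diffeomorphism $f$, then $X$ is the quotient of a complex torus by a finite group acting freely by affine maps. Every holomorphic automorphism of $X$, and in particular $f$, is affine.
\end{coralph}

For these manifolds, the hypotheses on the rank of the action in \cite[Corollary~E]{z1} are therefore unnecessary. We can also describe the set $\mathcal J(f)$ of $f$-invariant complex structures for every Anosov diffeomorphism of a torus.

\begin{coralph}\label{corD}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of $\TT^{2n}$, conjugate by $h$ to a linear automorphism $A$. If $h$ is not a $C^\infty$ diffeomorphism, then $\mathcal J(f)=\varnothing$. Otherwise,
\[\mathcal J(f)=\{h^*J:\ J\in\operatorname{End}(\RR^{2n}),\ J^2=-I,\ JA=AJ\}.\]
\end{coralph}

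\subsection{Further questions}
We do not prove Ghys' conjecture in full. In particular, the following case is left open.

\begin{question}
Does Theorem~\ref{thmA} hold for hyperbolic automorphisms of nilmanifolds, with $J$ left-invariant?
\end{question}

Our proof uses commutativity twice. The dilations of an unstable leaf multiply all constant $u$-forms by the same factor, and every coordinate of $h$ is a primitive of a closed current on $X$. We also do not know whether the Sobolev hypothesis in Theorem~\ref{thmB} can be dropped for non-hyperbolic $A$.

\section{Preliminaries}
\subsection{Three known results}
\begin{theorem}[Ma\~n\'e \cite{mane}]\label{mane}
Let $f$ be a diffeomorphism of a closed manifold. If $\{Df^jv\}_{j\in\ZZ}$ is unbounded for every tangent vector $v\ne0$, then the nonwandering set of $f$ is hyperbolic.
\end{theorem}

\begin{theorem}[Div-curl lemma \cite{mur,tar}]\label{divcurl}
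Let $\beta_k$ be closed $u$-forms on an open subset of $\RR^{2u}$ that converge weakly in $L^2_{\rm loc}$ to $\beta$. Then $\beta_k\wedge\bar\beta_k\to\beta\wedge\bar\beta$ as distributions.
\end{theorem}

Indeed, locally $\beta_k=d\gamma_k$ with $\gamma_k$ bounded in $W^{1,2}$, so one can integrate by parts and apply Rellich's theorem.

\begin{theorem}[Baladi--Tsujii {\cite[Theorems~2.1 and~2.2]{bt}}]\label{BT}
Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism. Let $(\mathcal Ls)(x)=M_x\,s(fx)$ act on sections of a smooth complex vector bundle $E$, where $M_x\colon E_{fx}\to E_x$ is smooth. For every $r>0$ there is a Banach space $\mathcal B$ of distributional sections, containing the smooth ones, on which $\mathcal L$ is bounded with essential spectral radius less than $r$. The function
\[d(t)=\exp\Big(-\sum_{N\ge1}\frac{t^N}{N}\sum_{f^Nx=x}\frac{\operatorname{tr}(M_xM_{fx}\cdots M_{f^{N-1}x})}{|\det(I-Df^N_x)|}\Big)\]
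extends holomorphically to $|t|<1/r$. Its zeros in this disc are the inverses of the eigenvalues of $\mathcal L$ of modulus greater than $r$, counted with algebraic multiplicity.
\end{theorem}

\subsection{Unstable leaves}\label{sec:leaves}
Let $f,A,h$ be as in Theorem~\ref{thmA}, and suppose that $f$ is Anosov; Proposition~\ref{anosov} will show that this is automatic. Composing $h$ with a translation, we may assume that $A$ is linear. Write $\RR^{2n}=U\oplus S$ for its unstable and stable subspaces, and set
\[x+v:=h^{-1}(h(x)+v),\qquad p:=h^{-1}(0).\]
Then $f(x+v)=fx+Av$ and $W^u(x)=x+U$. The leaves $W^u(x)$ are complex submanifolds of dimension $u$, where $\dim_\RR U=2u$. We orient $U$ so that the maps $v\mapsto x+v$ preserve orientation. Fix a Euclidean norm on $U$, with balls $B_R$ and volume form $dv$, and a Hermitian metric on $X$.

Let $m$ be the pull-back of the Haar probability measure by $h$. The action of $U$ on $X$ is minimal and uniquely ergodic. Hence, for continuous $\varphi$ and bounded convex sets $D\subset U$ whose inradius tends to infinity,
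\begin{equation}\label{ue}
\frac1{|D|}\int_D\varphi(x+v)\,dv\longrightarrow\int\varphi\,dm\quad\text{uniformly in }x.
\end{equation}

The local unstable manifolds form a compact family of complex discs, continuous in the $C^\infty$ topology. So Cauchy estimates hold uniformly on the leaves, and uniform limits of holomorphic functions or forms on converging discs are holomorphic. For a $u$-form $\alpha$, put $[\alpha]=i^{u^2}\alpha\wedge\bar\alpha$. If $\alpha$ is holomorphic on $W^u(x)$, then $[\alpha]\ge0$ and
\begin{equation}\label{mv}
\sup_{x+B_1}|\alpha|^2\le C\int_{x+B_2}[\alpha].
\end{equation}

Since $v\mapsto x+v$ is only continuous, we need a smooth substitute for it.

\begin{lemma}\label{smoothing}
There is a continuous map $g\colon X\to X$ with $g(x)\in x+B_1$ such that each map $g_x\colon U\to W^u(x)$, $g_x(v)=g(x+v)$, is smooth and proper of degree one, and $Dg_x(0)$ is continuous in $x$.
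\end{lemma}
\begin{proof}
Take a smooth embedding $\iota$ of $X$ in a Euclidean space, and a smooth probability density $\chi$ on $U$ supported very near $0$. The map $b(x)=\int\chi(v)\iota(x+v)\,dv$ is uniformly close to $\iota$ and is smooth along the $U$-action, with continuous derivatives. Let $g(x)$ be the point of $W^u_{\rm loc}(x)$ whose image is nearest to $b(x)$. The required regularity follows from that of the nearest-point projections. In the coordinate $v$, the map $g_x$ is at bounded distance from the identity, so it is proper of degree one.
\end{proof}

Let $f^Nq=q$. By the Poincar\'e--Dulac theorem (see \cite[Appendix]{rr}), there is a biholomorphism $z\colon W^u(q)\to\CC^u$ with $z(q)=0$ in which $f^N$ is a triangular polynomial automorphism. Its Jacobian is constant and its iterates have bounded degree. Thus the functions $z_i\circ f^{Nj}$, $j\in\ZZ$, span a finite-dimensional space, on which composition with $f^{-N}$ has spectral radius less than one. It follows that $q+v$ reaches a fixed neighbourhood of $q$ in $O(\log(2+|z(q+v)|))$ backward steps. It also does so in $O(\log(2+|v|))$ steps, and both $|z|$ and $|v|$ grow at most exponentially under forward iteration. Therefore
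\begin{equation}\label{poly}
|z(q+v)|\le C(1+|v|)^C,\qquad |v|\le C(1+|z(q+v)|)^C.
\end{equation}

\section{Proofs}
We first show that $f$ is Anosov. Sections~\ref{sec:vol}--\ref{sec:per} compute its periodic data in the notation of Section~\ref{sec:leaves}, and Section~\ref{sec:A} deduces Theorem~\ref{thmA}.

\subsection{Hyperbolicity}
Bedford--Dujardin \cite{bd} proved that hyperbolicity is a topological invariant of dissipative complex H\'enon maps. In our setting a direct argument is available: a Cauchy estimate gives a linear form of Lipschitz shadowing, whose relation to hyperbolicity is known from \cite{pt}.

\begin{proposition}\label{anosov}
Let $f$ be a holomorphic diffeomorphism of a compact complex manifold $X$, topologically conjugate to an Anosov diffeomorphism with dense periodic points. Then $f$ is Anosov.
\end{proposition}
\begin{proof}
The map $f$ is expansive, its periodic points are dense, and each fixed point $x$ of $f^N$ is isolated with index $\pm1$. For a holomorphic map the index is the multiplicity of the fixed point. Hence $I-Df^N_x$ is invertible.

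From a finite atlas we obtain uniformly bi-Lipschitz holomorphic charts $\phi_x$ with $\phi_x(0)=x$. Put $f_x=\phi_{fx}^{-1}\circ f\circ\phi_x$. Fix a ball $\BB_\rho\subset\CC^n$ so small that every $f_x$ is defined near $\overline\BB_\rho$ and $\phi_x(\overline\BB_\rho)$ is within an expansivity constant of $x$. There is $\delta>0$ such that, for all $x\in X$ and all sequences $(\zeta_j)_{j\in\ZZ}$ in $\overline\BB_\rho$,
\begin{equation}\label{inside}
\sup_j|\zeta_{j+1}-f_{f^jx}(\zeta_j)|\le\delta\quad\Longrightarrow\quad\zeta_j\in\BB_\rho\text{ for all }j.
\end{equation}
Otherwise, shifting the index and letting $\delta\to0$ would give two distinct orbits that violate expansivity.

Suppose that $f^Nx=x$, and define
\[\Phi(\zeta)=\big(\zeta_{j+1}-f_{f^jx}(\zeta_j)\big)_{j\in\ZZ/N\ZZ},\qquad\zeta\in(\BB_\rho)^N.\]
By \eqref{inside}, $\Phi$ is proper over $(\BB_\delta)^N$. Expansivity gives $\Phi^{-1}(0)=\{0\}$, and $D\Phi(0)$ is invertible because $I-Df_x^N$ is. So $\Phi$ has degree one over $(\BB_\delta)^N$ and has a holomorphic inverse $(\BB_\delta)^N\to(\BB_\rho)^N$. By the Schwarz lemma, $\|D\Phi(0)^{-1}\|\le\rho/\delta$ in the maximum norm. Thus every $N$-periodic sequence $v_j\in T_{f^jx}X$ satisfies
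\[\max_j|v_j|\le C\max_j|v_{j+1}-Df\,v_j|,\]
with $C$ independent of $x$ and $N$.

Since $N$ may be any multiple of the period and periodic points are dense, the same inequality holds for finitely supported sequences along any orbit. If $\{Df^jv\}$ is bounded, apply it to $v_j=\max(0,1-|j|/k)\,Df^jv$ and let $k\to\infty$. We get $v=0$, and Theorem~\ref{mane} applies.
\end{proof}

\subsection{A holomorphic volume form on the leaves}\label{sec:vol}
\begin{lemma}\label{blowdown}
Let $D\subset U$ be an open ball, $x_k\in X$ and $R_k\to\infty$. Let $\alpha_k$ be holomorphic $u$-forms on $W^u(x_k)$ with $\int_{x_k+R_kD}[\alpha_k]=O(R_k^{2u})$, and put
\[\hat\alpha_k(v)=(g_{x_k}^*\alpha_k)(R_kv)\in\Lambda^uU_\CC^*.\]
Then $\hat\alpha_k$ and $v\mapsto|\alpha_k|(x_k+R_kv)$ are bounded in $L^2_{\rm loc}(D)$. If $\hat\alpha_k$ converges weakly to $\beta$, then $d\beta=0$ and, for every $\phi\in C_c^\infty(D)$,
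\[R_k^{-2u}\int_{W^u(x_k)}\phi_k\,[\alpha_k]\longrightarrow\int_D\phi\,[\beta],\qquad\text{where }\phi_k(x_k+R_kv)=\phi(v).\]
\end{lemma}
\begin{proof}
By \eqref{mv}, the squares of both functions at $v$ are at most $C\int_{x_k+R_kv+B_2}[\alpha_k]$. Integrating in $v$ and using Fubini's theorem gives the bounds.

The form $\hat\alpha_k$ is $R_k^{-u}$ times the pull-back of $\alpha_k$ by $v\mapsto g_{x_k}(R_kv)$. Hence it is closed. This map has degree one, so
\[R_k^{-2u}\int\phi_k\,[\alpha_k]=\int\phi_k\big(g_{x_k}(R_kv)\big)\,[\hat\alpha_k]=\int\phi\,[\hat\alpha_k]+O(R_k^{-1}).\]
Now apply Theorem~\ref{divcurl}.
\end{proof}

Let $K\to X$ be the line bundle of $(u,0)$-forms on $E^u$. It is H\"older continuous, and $f$ acts on it by push-forward $f_*\colon K_x\to K_{fx}$. Choose a H\"older family $I$ of identifications between nearby fibres, equal to the identity on the diagonal. The usual holonomies $H_{x,v}\colon K_x\to K_{x+v}$ are
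\[H_{x,v}=\lim_{j\to\infty}f_*^{j}\,I\,f_*^{-j}\quad(v\in U),\qquad H_{x,v}=\lim_{j\to\infty}f_*^{-j}\,I\,f_*^{j}\quad(v\in S).\]
The limits exist because $K$ has rank one, so that the ratios of successive terms tend to $1$ exponentially fast. The holonomies are continuous in $(x,v)$, form cocycles over the actions of $U$ and of $S$, and satisfy $f_*H_{x,v}=H_{fx,Av}f_*$. We call a section \emph{parallel} if it is invariant under the holonomies with $v\in U$.

\begin{proposition}\label{volume}
There is a continuous nowhere vanishing section $\Omega$ of $K$, holomorphic on every unstable leaf, such that
\[f^*\Omega=c\,\Omega,\qquad |c|^2=|\det A|_U|,\qquad[\Omega]=dv\ \text{ on every leaf }x+U.\]
\end{proposition}
\begin{proof}
On $W^u(p)$, put $\Omega_0=dz_1\wedge\dots\wedge dz_u$. Then $f^*\Omega_0=c\,\Omega_0$ for a constant $c$. Since backward orbits in this leaf converge to $p$, the formula for $H_{x,v}$ shows that $\Omega_0$ is parallel.

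\emph{Step 1: a measurable parallel section.} By \eqref{poly}, $M(R)=\int_{p+B_R}[\Omega_0]$ grows at most polynomially. So $M(2R_k)\le CM(R_k)$ for some sequence $R_k\to\infty$. Let $\Omega_k$ be the positive multiple of $\Omega_0$ with $\int_{p+B_{R_k}}[\Omega_k]=R_k^{2u}$. By Lemma~\ref{blowdown}, a subsequence of $\hat\Omega_k$ converges weakly in $L^2_{\rm loc}(B_2)$ to a form $\beta$. Taking $\phi\ge0$ with $\phi=1$ on $B_1$ gives $\int\phi[\beta]\ge1$, so $\beta\ne0$. Choose $\psi\in C_c^\infty(B_2)$ with $\int\psi\beta\,dv\ne0$.

For a continuous section $\xi$ of $K^*$, set
\[\mathcal I_k(\xi)=\int\psi(v)\,\langle\xi,\Omega_k\rangle(p+R_kv)\,dv.\]
The Cauchy--Schwarz inequality, Lemma~\ref{blowdown} and \eqref{ue} give $\limsup|\mathcal I_k(\xi)|\le C\|\xi\|_{L^2(m)}$. Along a subsequence, $\mathcal I_k(\xi)\to\int\langle\xi,\sigma\rangle\,dm$ for an $L^2$ section $\sigma$ of $K$.

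Fix $w\in U$. Since $\Omega_k$ is parallel, replacing $\xi(x)$ by $\xi(x+w)\circ H_{x,w}$ has the same effect on $\mathcal I_k$ as replacing $\psi$ by $\psi(\cdot-w/R_k)$. This does not change the limit, so $\sigma$ is parallel almost everywhere.

To see that $\sigma\neq0$, define $\Xi(x)\colon K_x\to\Lambda^uU^*_\CC$ to be the holonomy from $x$ to $g(x)$ followed by pull-back under $Dg_x(0)$. Its components are continuous sections of $K^*$, and $\mathcal I_k(\Xi)=\int\psi\,\hat\Omega_k\,dv\to\int\psi\beta\,dv\ne0$.

\emph{Step 2: continuity.} This is the usual Liv\v sic argument. By ergodicity of the $U$-action, $\sigma\ne0$ almost everywhere, and every measurable parallel section is a constant multiple of $\sigma$. This applies to $f^*\sigma$. For $w\in S$, the ratio
\[r_w(x)=\sigma(x+w)\big/H_{x,w}\sigma(x)\]
therefore satisfies $r_{Aw}\circ f=r_w$. So $r_w$ has the same distribution as $r_{A^jw}$. Translation is continuous in $L^2$ and $A^jw\to0$, so $r_{A^jw}\to1$ in measure. Hence $r_w=1$ almost everywhere.

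By Fubini's theorem there is $x$ such that
\[\sigma(x+w+v)=H_{x+w,v}H_{x,w}\sigma(x)\quad\text{for a.e. }(v,w)\in U\times S.\]
The right side is continuous in $(v,w)$, so $\sigma$ has a continuous representative $\Omega$. It is parallel, and by minimality it vanishes nowhere. On the dense leaf $W^u(p)$ it is a constant multiple of $\Omega_0$. Thus it is holomorphic on every leaf, and $f^*\Omega=c\,\Omega$.

\emph{Step 3: the volume.} Put $\mu_x(D)=\int_{x+D}[\Omega]$ for $D\subset U$. Let $\chi$ be a continuous probability density supported in $B_1$. The function $a(x)=\int\chi\,d\mu_x$ is continuous and positive. The measure $\mu_x(D)$ lies between the integrals of $a(x+v)$ over the inner and outer unit neighbourhoods of $D$. For any ball $B\subset U$, \eqref{ue} therefore gives
\[\kappa:=\int a\,dm=\lim_{j\to\infty}\frac{\mu_{f^jx}(A^jB)}{|A^jB|}=\frac{\mu_x(B)}{|B|}\lim_{j\to\infty}\Big(\frac{|c|^2}{|\det A|_U|}\Big)^j.\]
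Hence $|c|^2=|\det A|_U|$ and $\mu_x=\kappa\,dv$. Finally, rescale $\Omega$ so that $\kappa=1$.
\end{proof}

\subsection{Holomorphic functions at large scales}
Define
\[\omega(x)=(g_x^*\Omega)(0),\qquad\omega_0=\int\omega\,dm\in\Lambda^uU_\CC^*,\qquad Z=\{\xi\in U_\CC^*:\xi\wedge\omega_0=0\}.\]
The function $\omega$ is continuous, and $(g_x^*\Omega)(v)=\omega(x+v)$.

\begin{lemma}\label{compact}
We have $[\omega_0]=dv$. Moreover, let $D\subset U$ be an open ball, $x_k\in X$ and $R_k\to\infty$. Let $P_k$ be holomorphic functions on $W^u(x_k)$ such that $F_k(v)=P_k(x_k+R_kv)$ is bounded in $L^2(D)$. Then a subsequence of $F_k$ converges strongly in $L^2_{\rm loc}(D)$ to a function $F$ with $dF\wedge\omega_0=0$.
\end{lemma}
\begin{proof}
We may assume that $F_k\to F$ weakly. Fix $r\geq1$. As $j\to\infty$, the diameter of $y+A^{-j}B_r$ tends to zero uniformly in $y$. For $P$ holomorphic on $W^u(x)$, apply \eqref{mv} and the Cauchy estimate to $P\circ f^j$ near $f^{-j}x$. Since $[\Omega]=dv$, we obtain for large $j$
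\[\sup_{|w|\le r}|P(x+w)-P(x)|^2\le\frac{\varepsilon_j}{|A^jB_2|}\int_{A^jB_2}|P(x+w)|^2\,dw,\]
where $\varepsilon_j\to0$ does not depend on $P$ or $x$. Take $P=P_k$ and $x=x_k+R_kv$, integrate in $v$, and let first $k$ and then $j$ tend to infinity. This gives
\begin{equation}\label{osc}
\sup_{|w|\le r}|F_k(v+w/R_k)-F_k(v)|\longrightarrow0\quad\text{in }L^2_{\rm loc}(D).
\end{equation}

Let $\alpha_k=P_k\Omega$, so that $\hat\alpha_k(v)=P_k(g(x_k+R_kv))\,\omega(x_k+R_kv)$. For $\phi\in C_c^\infty(D)$, \eqref{osc} and a change of variables give
\[\int\phi\,\hat\alpha_k\,dv=\int\phi(v)F_k(v)\,\omega(x_k+R_kv+w)\,dv+o(1),\]
uniformly in $|w|\le r$. Average over $w\in B_r$. By \eqref{ue}, the averages of $\omega$ tend uniformly to $\omega_0$ as $r\to\infty$. Hence $\hat\alpha_k\to F\omega_0$ weakly. Lemma~\ref{blowdown} now yields $dF\wedge\omega_0=0$ and
\[\int\phi\,|F_k|^2\,dv\longrightarrow\int\phi\,|F|^2\,[\omega_0].\]
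The case $P_k=1$ shows that $[\omega_0]=dv$. In general we get convergence of local $L^2$ norms, so the weak convergence is strong.
\end{proof}

If a nonzero real covector $\xi$ belonged to $Z$, then $\omega_0$ would be divisible by $\xi$ and $[\omega_0]$ would vanish. Hence $Z\cap\bar Z=0$, and $e:=\dim_\CC Z\le u$. A basis of $Z$ defines a surjective real-linear map $\ell\colon U\to\CC^e$. The equation $dF\wedge\omega_0=0$ says that $dF$ takes values in $Z$. On a ball, this means that $F=Q\circ\ell$ with $Q$ holomorphic.

We write
\[\|F\|_R^2=\frac1{|B_R|}\int_{B_R}|F|^2\,dv,\qquad\|P\|_{x,R}=\|P(x+\cdot)\|_R.\]

\begin{lemma}\label{growth}
Let $V$ be a space of holomorphic functions on $W^u(x)$ with a basis $P_1,\dots,P_\nu$ such that $\|P_i\|_{x,R}=O(R^{d_i})$ as $R\to\infty$. Then there are $R_k\to\infty$ and bases $(P_{k,i})_i$ of $V$ with the following properties.
\begin{itemize}
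\item The functions $P_{k,i}(x+R_kv)$ are orthonormal for $\|\cdot\|_1$, and converge in $L^2_{\rm loc}(U)$ to a basis of a $\nu$-dimensional space $V_\infty$ of holomorphic polynomials in $\ell$.
\item The space $V_\infty$ has a basis whose degrees add up to at most $\frac12+\sum d_i$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\Delta(R)$ be the Gram determinant of $(P_i)$ for $\|\cdot\|_{x,R}$, and let $a=1+2\sum d_i$. By Hadamard's inequality, $R^{-a}\Delta(R)\to0$. Let $R_k$ maximize this function on $[k,\infty)$, and choose $(P_{k,i})_i$ orthonormal for $\|\cdot\|_{x,R_k}$.

For $t\ge1$, the Gram matrix of this basis for $\|\cdot\|_{x,tR_k}$ has determinant at most $t^a$. Its eigenvalues are at least $t^{-2u}$, and hence at most $t^{a+2u\nu}$. By Lemma~\ref{compact} and a diagonal argument, the rescaled functions subconverge in $L^2_{\rm loc}(U)$. The limits are orthonormal entire functions of $\ell$ of polynomial growth, so they are polynomials. Their Gram determinant for $\|\cdot\|_t$ is at most $t^a$.

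Choose a basis of $V_\infty$ with linearly independent leading homogeneous parts, of degrees $d_i'$. As $t\to\infty$, its Gram determinant is comparable to $t^{2\sum d_i'}$. Thus $2\sum d_i'\le a$.
\end{proof}

\begin{lemma}\label{rank}
We have $e=u$. There are $R_k\to\infty$, $v_0\in U$, and holomorphic maps $P_k\colon W^u(p)\to\CC^u$ such that $P_k(p+R_k(v_0+v))$ converges in $L^2_{\rm loc}(U)$ to a polynomial map $\ell(v)+O(|v|^2)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{growth} to the polynomials of degree at most $d$ in $z$. Here $\nu=\binom{d+u}{u}$ and, by \eqref{poly}, $d_i\le Cd$ with $C$ independent of $d$. So the subspace $V'\subset V_\infty$ of polynomials of degree at most $2Cd+1$ has dimension at least $\nu/2$.

A basis of $V'$ defines a polynomial map on $\CC^e$. Let $r\le e$ be its maximal rank. Choose an affine $r$-plane through a point of maximal rank, transverse there to the kernel of the differential. By the constant rank theorem, an element of $V'$ that vanishes on this plane vanishes on an open set. Restriction to the plane is therefore injective, and $\dim V'=O(d^r)$.

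For large $d$ this forces $r=e=u$. Choose $u$ elements of $V'$ whose differentials are independent at some point $\ell(v_0)$, and compose with a complex affine map of $\CC^u$.
\end{proof}

\subsection{Functions of almost linear growth}\label{sec:linear}
From now on $\ell\colon U\to\CC^u$ is an isomorphism and $U^*_\CC=Z\oplus\bar Z$. Put $\varepsilon=1/(4u+4)$.

\begin{proposition}\label{linear}
For every $x\in X$ there are holomorphic functions $P_1,\dots,P_u$ on $W^u(x)$, linearly independent modulo constants, with $\|P_i\|_{x,R}=O(R^{1+\varepsilon})$.
\end{proposition}
\begin{proof}
We use small constants $\delta,\theta>0$, to be fixed below. Call a holomorphic map $P\colon W^u(y)\to\CC^u$ \emph{flat at $(y,R)$} if
\[F(v)=R^{-1}P(y+Rv)\quad\text{satisfies}\quad\|F-\ell\|_1\le\delta.\]
We take $\delta$ so small that the components of a flat map are linearly independent modulo constants.

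\emph{Step 1: flatness passes to smaller scales.} We claim that there is $R_0\ge1$ with the following property. If $P$ is flat at $(y,R)$ and $R\ge R_0$, then $T\circ P$ is flat at $(y,\theta R)$ for a complex affine map $T$ with $\|DT\|\le2$ and $|T(0)|\le R$.

By Lemma~\ref{compact} and an argument by contradiction, once $R$ is large in terms of $\delta$ and $\theta$ there is a holomorphic map $Q$ on $\ell(B_1)$ with
\[\|Q\circ\ell-\ell\|_1\le\delta,\qquad\|F-Q\circ\ell\|_\theta\le\delta\theta/4.\]
Let $Q_1$ be the affine Taylor polynomial of $Q$ at $0$. The Cauchy estimates give, with $C$ depending only on $\ell$ and the norm of $U$,
\[|Q_1(0)|+\|DQ_1-I\|\le C\delta,\qquad|(Q-Q_1)(\ell v)|\le C\delta|v|^2\quad(|v|\le\tfrac12).\]
Choose $\delta$ and $\theta\le\frac12$ with $C\delta\le\frac12$, $C\theta\le\frac14$ and $\theta^{-\varepsilon}\ge2$. Then
\[\|Q_1^{-1}\circ F-\ell\|_\theta\le2(\delta\theta/4+C\delta\theta^2)\le\delta\theta.\]
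So $T(\zeta)=RQ_1^{-1}(\zeta/R)$ has the required properties.

\emph{Step 2: flat maps near $x$.} Take $P_k,R_k,v_0$ from Lemma~\ref{rank}. By minimality, there are $w_k\in U$ with $|w_k|=o(R_k)$ and
\[y_k:=p+R_kv_0+w_k\longrightarrow x.\]
The maps $P_k(y_k+R_kv)$ still converge in $L^2_{\rm loc}$ to $\ell(v)+O(|v|^2)$. Fix a small $t>0$. For large $k$, the map $R_kP_k$ is then flat at $(y_k,R)$ for every $R\in[\theta tR_k,tR_k]$. Put $r_j=R_0\theta^{-j}$, and choose $j_k\to\infty$ with $r_{j_k}$ in this interval.

\emph{Step 3: iteration.} Start from $P_{k,j_k}=R_kP_k$ and apply Step~1 repeatedly. We obtain maps $P_{k,j}=T_{k,j}\circ P_{k,j+1}$, flat at $(y_k,r_j)$, for $0\le j<j_k$. The bounds on $T_{k,j}$ give
\[\|P_{k,0}\|_{y_k,r_j}\le C\,2^jr_j\le C\,r_j^{1+\varepsilon}\qquad(0\le j\le j_k).\]
By \eqref{mv} and the Cauchy estimates, a subsequence of $P_{k,0}(y_k+\cdot)$ converges locally uniformly to $P(x+\cdot)$, where $P$ is holomorphic on $W^u(x)$. This map satisfies the same growth bound and is flat at $(x,R_0)$. Its components are the required functions.
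\end{proof}

\subsection{Periodic data}\label{sec:per}
\begin{proposition}\label{periodic}
There are $\lambda_1,\dots,\lambda_n\in\CC$ such that the eigenvalues of $A$ are $\lambda_1,\bar\lambda_1,\dots,\lambda_n,\bar\lambda_n$ and, whenever $f^Nq=q$, the complex-linear map $Df^N_q$ has eigenvalues $\lambda_1^N,\dots,\lambda_n^N$. Exactly $u$ of the $\lambda_i$ have modulus greater than one.
\end{proposition}
\begin{proof}
Let $V$ be the space of holomorphic functions on $W^u(q)$ with $\|P\|_{q,R}=O(R^{1+\varepsilon})$. It is invariant under composition with $f^N$, and $\dim V\ge u+1$ by Proposition~\ref{linear}.

Apply Lemma~\ref{growth} to a subspace of dimension $\nu\le u+2$ that contains the constants. The degrees in the limit add up to at most $\frac12+(\nu-1)(1+\varepsilon)<\nu$, and at most one of them is zero. So all the limits are affine functions of $\ell$, and $\nu\le u+1$. It follows that $\dim V=u+1$ and $V_\infty=\CC\oplus Z$.

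Let $F_{k,i}(v)=P_{k,i}(q+R_kv)$ be the bases given by Lemma~\ref{growth} for $V$. In the $k$-th basis, the matrix of $P\mapsto P\circ f^N$ has entries $\langle F_{k,i}\circ A^N,F_{k,j}\rangle$, where the inner product is that of $\|\cdot\|_1$. These matrices are all similar, and they converge. Passing to the limit shows that $V_\infty$ is invariant under $F\mapsto F\circ A^N$, and that the two operators have the same characteristic polynomial.

Taking $q=p$ and $N=1$, we see that $Z$ is $A$-invariant. Let $\lambda_1,\dots,\lambda_u$ be the eigenvalues of $A$ on $Z$. Since $U_\CC^*=Z\oplus\bar Z$, the eigenvalues of $A|_U$ are these numbers and their conjugates. By Proposition~\ref{volume}, $|\lambda_1\cdots\lambda_u|=|c|$.

Return to a general $q$. Let $P=(P_1,\dots,P_u)$ be a basis of the functions in $V$ that vanish at $q$. Then $P\circ f^N=MP$ for a matrix $M$ with eigenvalues $\lambda_1^N,\dots,\lambda_u^N$. It remains to show that $DP_q$ is invertible.

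By \eqref{mv} and \eqref{poly}, the $P_i$ are polynomials in $z$. They are algebraically independent. Indeed, there are invertible affine maps $T_k$ with $T_kP(q+R_kv)\to\ell(v)$ in $L^2_{\rm loc}$, hence almost everywhere along a subsequence. If $Q\circ P=0$ for a nonzero polynomial $Q$, then suitable multiples of $Q\circ T_k^{-1}$ subconverge to a nonzero polynomial that vanishes on $\ell(U)=\CC^u$. This is impossible.

Therefore $dP_1\wedge\dots\wedge dP_u=\varphi\,\Omega$ with $\varphi\not\equiv0$. Since $|\det M|=|c|^N$, we have $|\varphi\circ f^N|=|\varphi|$. Backward orbits under $f^N$ converge to $q$, so $|\varphi|$ is constant and $\varphi(q)\ne0$. Thus $DP_q$ conjugates $Df^N_q|_{E^u}$ to $M$.

The same argument for $f^{-1}$ treats $E^s$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}\label{sec:A}
By Proposition~\ref{anosov}, $f$ is Anosov, so Proposition~\ref{periodic} applies. Let $\mathcal L=f^*$ act on $(0,1)$-forms. The map $f^N$ has $|\det(I-A^N)|$ fixed points. At each of them,
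\[|\det\nolimits_\RR(I-Df^N)|=|\det(I-A^N)|,\]
and the trace of $Df^N$ on $(0,1)$-covectors is $\sum_i\bar\lambda_i^N$. The function of Theorem~\ref{BT} is therefore
\[d(t)=\prod_{i=1}^n(1-\bar\lambda_it).\]
Take $r<1$ in that theorem. We obtain an $\mathcal L$-invariant splitting $\mathcal B=\mathcal E\oplus\mathcal B'$, where $\dim\mathcal E=u$ and $\mathcal L^j\to0$ on $\mathcal B'$.

Lift $f$ and $h$ to the universal cover $\widetilde X$ so that $\tilde h\circ\tilde f=A\circ\tilde h$, and write $\tilde h=(h^u,h^s)\in U\oplus S$. Approximating $h$ by a smooth map gives a smooth $\eta\colon\widetilde X\to U$ such that $\eta-h^u$ descends to $X$. Then
\[A^{-j}\eta\circ\tilde f^j-h^u=A^{-j}(\eta-h^u)\circ\tilde f^j\longrightarrow0\quad\text{uniformly}.\]
Hence, as $U_\CC$-valued currents on $X$,
\[\bar\partial h^u=\lim_{j\to\infty}A^{-j}\mathcal L^j\bar\partial\eta.\]
The form $\bar\partial\eta$ is smooth, so it belongs to $\mathcal B\otimes U_\CC$. Its component in $\mathcal B'\otimes U_\CC$ contributes nothing to the limit. Since $\mathcal E$ is finite-dimensional, we conclude that $\bar\partial h^u\in\mathcal E\otimes U_\CC$.

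Consider the linear map
\[U^*_\CC\longrightarrow\mathcal E,\qquad\xi\longmapsto\bar\partial(\xi\circ h^u).\]
Its source has dimension $2u$ and its target has dimension $u$. So its kernel $Y^u$ has dimension at least $u$. For $\xi\in Y^u$, the function $\xi\circ h^u$ is holomorphic by Weyl's lemma. A real-valued holomorphic function is constant and $h^u$ is onto, so $Y^u\cap\overline{Y^u}=0$. Thus $U_\CC^*=Y^u\oplus\overline{Y^u}$.

The same argument for $f^{-1}$ gives $S^*_\CC=Y^s\oplus\overline{Y^s}$, with $\xi\circ h^s$ holomorphic for $\xi\in Y^s$. Let $J$ be the linear complex structure on $\RR^{2n}$ whose $(1,0)$-forms are $Y^u\oplus Y^s$. Then $h\colon X\to(\TT^{2n},J)$ is a holomorphic bijection, and hence is biholomorphic. \qed

\subsection{Proof of Theorem~\ref{thmB}}
As in \cite{z1}, we reduce the problem to eigenfunctions of $A$. These are smooth: each eigenspace is one-dimensional by ergodicity, and smooth eigenfunctions are dense in it by \cite[Section~2.2]{dwwx}. The new points are to use a kernel in place of the tensor $h_*J_X$, which is not yet defined, and recurrence in place of boundedness.

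Put $\psi=h^{-1}$ and $n=\dim_\CC X$, and let $\mathfrak g$ be the Lie algebra of $G$. In the left-invariant trivialization, $DA$ is a constant $L\in GL(\mathfrak g)$. For almost every $y$, the weak derivative defines
\[\fq_y=\{V\in\mathfrak g_\CC:\ D\psi_yV\in T^{0,1}X\}.\]
This is the kernel of a linear map from $\CC^{2n}$ to $\CC^n$, so $\dim\fq_y\ge n$. Differentiating $\psi\circ A=f\circ\psi$ gives $\fq_{Ay}=L\fq_y$. In particular, the dimension is almost everywhere constant.

Write $L=L_eL'$ using the real Jordan decomposition, where $L_e$ preserves an inner product, $L'$ has positive eigenvalues, and the two commute. On a Grassmannian, every forward $L'$-orbit converges to a fixed point of $L'$, as one sees in the Pl\"ucker embedding. Hence every $L$-recurrent point is fixed by $L'$. Poincar\'e recurrence gives $\fq_{Ay}=L_e\fq_y$ almost everywhere.

The orthogonal projection $\Pi_y$ onto $\fq_y$ is bounded and satisfies $\Pi_{Ay}=L_e\Pi_yL_e^{-1}$. In an eigenbasis of $L_e$, its nonzero entries are eigenfunctions of $A$. So $\fq$ agrees almost everywhere with a smooth subbundle, which is constant if $A$ is weakly mixing. Since $A$ has a dense orbit, all the fibres of this subbundle lie in one orbit of the compact group $\overline{\langle L_e\rangle}\subset GL(\mathfrak g)$. Hence $\fq\cap\bar\fq$ has constant rank.

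Let $P$ be a local holomorphic function on $X$ and let $V$ be a smooth section of $\fq$. Since $P\circ\psi\in W^{1,1}_{\rm loc}$, we have $V(P\circ\psi)=0$ as a distribution. If $\fq\cap\bar\fq\ne0$, we could take $V$ locally real and nonzero. Then $\psi$ would be constant along its flow lines, contradicting injectivity. Thus $\mathfrak g_\CC=\fq\oplus\bar\fq$, and $\fq$ is the $(0,1)$-bundle of a smooth almost complex structure $J$.

For a local frame $(V_i)$ of $\fq$, the elliptic operator $\sum\bar V_iV_i$ annihilates $P\circ\psi$. So $\psi$ is smooth, and $D\psi\circ J=J_X\circ D\psi$. The set where $D\psi$ is invertible is open and $A$-invariant, and it is nonempty by Sard's theorem. By ergodicity it is dense. The Nijenhuis tensor of $J$ vanishes on this set, hence everywhere, and $J$ is integrable by the Newlander--Nirenberg theorem.

Now $\psi$ is a holomorphic bijection, so $h$ is a $C^\infty$ diffeomorphism and $h_*J_X=J$. If $A$ is weakly mixing, then $J$ is constant in our trivialization, that is, left-invariant. Finally, $h$ is now bi-Lipschitz, so \cite[Theorem~A]{z1} places $J$ in a finite-dimensional space depending only on $A$. \qed

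\subsection{Proofs of Corollaries~\ref{corC} and~\ref{corD}}
In Corollary~\ref{corC}, the group $\pi_1(X)$ is finitely generated. So the subgroup defining the given cover contains a characteristic subgroup of finite index. The corresponding cover $\widehat X$ is homeomorphic to a torus, and every holomorphic automorphism of $X$ lifts to it. By \cite{fra,man}, the lift of $f$ is topologically conjugate to a hyperbolic toral automorphism. Theorem~\ref{thmA} shows that $\widehat X$ is a complex torus. Holomorphic automorphisms of a complex torus are affine, and this applies both to the deck transformations and to the lifts.

In Corollary~\ref{corD}, the map $A$ is expansive and hence hyperbolic. If $J'\in\mathcal J(f)$, apply Theorem~\ref{thmA} to $(\TT^{2n},J')$. It shows that $h$ is a $C^\infty$ diffeomorphism and that $J'=h^*J$ for a linear complex structure $J$ commuting with $A$. Conversely, if $h$ is a $C^\infty$ diffeomorphism, every such $h^*J$ is $f$-invariant. \qed

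\end{document}
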